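# A Quasiregular Map Branched over a Cantor Set

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quasiregular map $f\colon S^4\to S^4$ is constructed whose branch set is a Cantor set. The map is assembled from finitely many generators, which are used at all scales.

## 1. Introduction

### 1.1. Quasiregular Maps

A non-constant holomorphic function is locally injective outside a discrete set. In higher dimensions the place of holomorphic functions is taken by *quasiregular* maps. These are the continuous maps $f\in W^{1,n}_{\rm loc}$ that satisfy
$$|Df|^n\le K\det Df$$
almost everywhere, for some constant $K$. By Reshetnyak's theorem such a map is either constant, or discrete and open; see [Ri]. Its *branch set* $B_f$ consists of the points where it is not a local homeomorphism.

### 1.2. Small Branch Sets

For a discrete open map between $n$-manifolds, the topological dimension of $B_f$ is at most $n-2$ (Černavskii and Väisälä, see [Vä]). Equality holds for branched piecewise linear maps. The question whether the dimension can be smaller goes back to Church and Hemmingsen [CH]. For $n\ge5$, Church and Timourian [CT] obtained topological examples with $\dim B_f=n-4$ from the double suspension theorem. Aaltonen and Pankka [AP] showed that $\dim B_f<n-2$ forces the local monodromy groups to be perfect.

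Heinonen [He] asked which sets occur as branch sets of *quasiregular* maps. Here there is a metric restriction as well: if $B_f\neq\emptyset$, then $f(B_f)$ has positive $(n-2)$-dimensional Hausdorff measure [Ri]. The constructions closest to ours are those of Heinonen and Rickman [HR] in dimension three and of Pankka and Wu [PW] in dimension four. Their branch sets *contain* wild Cantor sets, along with parts of dimension $n-2$. We know of no published example of a branched quasiregular map with $\dim B_f<n-2$, in any dimension.

### 1.3. Results and Outline

**Theorem 1.** *There is a quasiregular map $f\colon S^4\to S^4$ whose branch set $B_f$ is a Cantor set. Moreover, $f$ is injective on $B_f$, and $f^{-1}(f(B_f))=B_f$.*

By a theorem of Martin [Ma], every branch set of a quasiregular self-map of $S^n$ is also the branch set of a uniformly quasiregular one. So this Cantor set is the branch set of a uniformly quasiregular map too.

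We follow the scheme by which Meyer [Me] maps a snowball to the unit ball. Domain and range are decomposed in the same pattern, and up to similarities only finitely many maps between corresponding parts are used. The scaling factors vary from part to part, but the distortion does not see them. On the limit set the map is determined by intersecting nested sets.

Our parts are called *pieces*. A piece is a piecewise linear branched cover $f\colon\tilde P\to P$ between compact $4$-manifolds in $\mathbb R^4$, unbranched on the boundary. To *refine* it means to change it in the interior so that all branching takes place in smaller pieces, its *children*. Precise definitions are given in Section 3. The difficulty is to return to a finite list of pieces up to similarity, in domain and range at once. This is done in two stages.

**Theorem 1A.** *There are finite sets $\mathcal M$ and $\mathcal F$ of pieces with the following properties.*

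1. *Every piece has a refinement whose children are PL equivalent to members of $\mathcal M$. Every member of $\mathcal F$ is PL equivalent to a member of $\mathcal M$.*
2. *For each $f\colon\tilde P\to P$ in $\mathcal M$ there are finite cubical $2$-complexes $\tilde K\subset\operatorname{int}\tilde P$ and $K\subset\operatorname{int}P$ as follows. For every $\delta>0$ there is a refinement of $f$ with at least two children, all similar to members of $\mathcal F$. Their domains and ranges have diameter less than $\delta$, and lie within distance $\delta$ of $\tilde K$ and $K$ respectively.*

Section 2 shows how to cut a branch set without changing domain or range. In Section 3 this is used to decompose any piece into pieces of finitely many topological types. Their shapes are controlled in Section 4, where Theorem 1A is proved.

A *generator* for a piece $f\colon\tilde P\to P$ consists of a Lipschitz quasiregular map $G\colon \tilde P\to P$, equal to $f$ on $\partial\tilde P$, and disjoint sets $P_1,\dots,P_r\subset\operatorname{int}P$ with $r\ge2$. We require that $G$ is a covering over $P\setminus\bigcup\operatorname{int}P_i$. We also require that the maps $G^{-1}(P_i)\to P_i$ are pieces, with at most half the diameter of $f$ in both domain and range. They are again called children.

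**Theorem 1B.** *There is a finite set $\mathcal F'$ of pieces, each PL equivalent to a member of $\mathcal M$, with the following property. Every piece that is PL equivalent to a member of $\mathcal M$ has a generator whose children are similar to members of $\mathcal F'$.*

This is proved in Section 5, and Theorem 1 follows by iteration in Section 6.

Three further ideas are borrowed. Four-dimensional covers were built from moves between three-dimensional ones by Montesinos and Piergallini; see [Pi]. Making a set small in one direction at a time comes from Blankinship's version of Antoine's necklace [Bl]. The corrugations in Section 5 are those of Nash [Na].

### 1.4. Notation

We write $I=[0,1]$, and $D,\tilde D,E$ for $2$-discs. The alternating group on $m$ letters is $A_m$. Manifolds are oriented, and equivalences preserve orientation.

Until Section 5 everything is piecewise linear (PL), and ambient isotopies fix the boundary. We use regular neighborhoods, uniqueness of collars, isotopy extension, the disc theorem, and the Alexander trick without comment; see [RS]. Recall two consequences of general position in the interior of a $4$-manifold. Graphs can be moved off $2$-complexes, and homotopic embeddings of a graph are ambient isotopic.

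### 1.5. Two Known Theorems

The first is the irreducibility of pure-cycle Hurwitz spaces of genus zero, stated topologically.

**Theorem** (Liu–Osserman [LO]). *Let $p,q\colon S^2\to S^2$ be branched covers of the same degree, with exactly one branch point over each branch value. Suppose a bijection between their branch values preserves the local degrees. Then it is induced by a homeomorphism $h$ of $S^2$ such that $h\circ p=q\circ\tilde h$ for a homeomorphism $\tilde h$. Both $h$ and $\tilde h$ preserve orientation.*

The second is the relative form of the uniqueness of smoothings of a PL $4$-manifold, due to Munkres and Cerf; see [Mu], [Ce], [HM].

**Theorem** (Smoothing). *Let $e\colon P\to P'$ be a PL homeomorphism between compact $4$-manifolds in $\mathbb R^4$, and let $A\subset\operatorname{int}P$ be compact. There is a piecewise smooth bi-Lipschitz homeomorphism $P\to P'$ that equals $e$ near $\partial P$ and is a diffeomorphism near $A$.*

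## 2. Cutting the Branch Set

### 2.1. Cubic Covers

Let $f\colon\tilde M\to M$ be a PL branched cover of compact manifolds, with $f^{-1}(\partial M)=\partial\tilde M$, which is a product near the boundary. We always write $Z=f(B_f)$. We call $f$ *cubic* if each fiber contains at most one branch point, and $f$ has the following form at interior branch points.

- In dimension two it is $z\mapsto z^3$.
- In dimension three it is either $(z,t)\mapsto(z^3,t)$, or the cone over the cubic cover $S^2\to S^2$ of degree $4$. The latter has three branch values, so $Z$ is locally a *tripod*.
- In dimension four it is the cone over a cubic cover $S^3\to S^3$.

In dimension four, $Z$ is a $2$-complex. Apart from finitely many points it consists of *surface points* and *triple points*, where $f$ is the product of an interval with the first or second three-dimensional model.

The points of an unbranched fiber are called *letters*. The *group* of a connected polyhedron $X\subset M$ is the monodromy group over $U\setminus Z$, where $U$ is a regular neighborhood of $X$. A meridian of $Z$ acts as a $3$-cycle. Recall that $3$-cycles whose supports are connected by overlaps generate the alternating group on the union of their supports.

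If the group of a region is $A_m$, where $m=\deg f$, then paths in it can be *steered*. This means that, by inserting a loop, we can prescribe the transport of any $m-2$ letters along a path.

A disc in a two-dimensional range, or a ball in a three-dimensional range, is *simple* if exactly one component of its preimage contains branch points, and this component is again a disc or ball. The letters in this component are *its letters*. A simple disc with $k$ branch values has $2k+1$ letters. A simple $3$-ball with $k$ branch values on its boundary has $k+1$ letters. We will often use the following observation.

> **(2.1)** If two disjoint simple balls are joined by an unbranched tube, along which they have exactly one letter in common, then the union is simple.

### 2.2. Exchanges

Let $V$ be a simple $3$-ball with branched component $\tilde V$. An *exchange* replaces $f|\tilde V$ by another cubic cover $\tilde V\to V$ with the same boundary values. By the Alexander trick, any cubic cover between $3$-balls can be inserted, provided its boundary is equivalent to the given one.

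**Lemma 2.1.** *Let $V$ be a simple $3$-ball.*

1. *Partition $Z\cap\partial V$ into sets of two or three points. After an exchange, $Z\cap V$ consists of disjoint arcs and tripods that induce this partition.*
2. *Suppose $Z\cap\partial V$ lies in disjoint simple discs, which are matched in pairs with equally many branch values. After an exchange, $Z\cap V$ lies in disjoint simple tubes $D\times I$, each joining the two discs of a pair.*

*Proof.* For (1), take one ball with a single arc or tripod for each set of the partition, and join these balls by (2.1). By the Liu–Osserman theorem, the boundary of the resulting cover is equivalent to the given one, with the required matching of branch values.

For (2), replace the cover over a disc with $k$ branch values by the cyclic cover of degree $2k+1$. For each pair take a ball with a single arc of this local degree, and join the balls as in (2.1). The Liu–Osserman theorem again identifies the boundaries. Now remove tubes around the arcs, and restore the original covers over the discs. Over the boundary of each tube we obtain a cubic cover by a sphere, with $2k$ branch values. Fill it in as in (1). Upstairs we have only reglued some balls, so the total space is a ball. ∎

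A *$k$-rope* is a set $D\times I$ over which the cover consists of $p\times{\rm id}$ and unbranched components. Here $p\colon\tilde D\to D$ is a cubic cover of discs with $k$ branch values. A *closed $k$-rope* is defined in the same way with $D\times S^1$.

For the next two lemmas, let $g\colon\tilde Y\to Y$ be a three-dimensional cubic cover of degree $m\ge61$ with group $A_m$. Assume that $Y$ is a regular neighborhood of a connected graph containing $Z\ne\emptyset$.

**Lemma 2.2.** *After finitely many exchanges, $Z$ lies in disjoint closed $2$-ropes and $3$-ropes, with at least one $3$-rope.*

*Proof.* We may move $Z$ by isotopies, since we could instead move the balls and ropes by the inverse isotopies. All balls and ropes will be thin, so their complement is connected and contains $\partial Y$. The group of $\partial Y$ is $A_m$. Thus paths in this complement can always be steered.

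Choose disjoint simple balls of three kinds, called *junctions*.

- The trivalent graph $Z$ has an even number of vertices. Pair them, and join small balls around the two vertices of each pair by (2.1). Such a junction has $7$ letters and meets $Z$ in $6$ boundary points.
- Joining small balls around two points on edges by (2.1) gives a $2$-rope $\rho$. Join the two end segments of $\rho$ to each other by (2.1). This junction has $9$ letters. Its boundary meets the rest of $\rho$ in two discs, and meets $Z$ in $4$ further points.
- Add small balls centered on edges, until every component of $Z$ outside $\rho$ and the junctions is an arc joining two distinct junctions.

Call these remaining arcs *single*. Each junction meets an even number of single arcs, at most $6$.

We treat the single arcs one at a time. Each treatment will add $4$ letters to the two junctions involved. So a junction that still meets a single arc has at most $27$ letters.

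Let $a$ be a single arc joining junctions $V$ and $V'$. Since $m\ge61$, there are four letters along $a$ that belong to neither $V$ nor $V'$. Pull a finger of a $2$-rope along a steered path to the middle of $a$. Steer so that it arrives with one letter of $a$ and the four chosen letters. Then spread the tip of the finger along $a$, until it reaches slightly into $V$ and $V'$.

Now $a$ and the tip form a $3$-rope from $V$ to $V'$. Both junctions remain simple, as in (2.1). On each of them, the end of $a$ has been replaced by one end of a $3$-rope and one end of a $2$-rope.

When no single arc is left, each junction meets an even number of ends of $2$-ropes, and an even number of ends of $3$-ropes. Apply Lemma 2.1(2) in every junction. Then $Z$ lies in disjoint solid tori, each a cyclic chain of simple tubes with the same number of letters.

Remove from such a torus one rope, with cross-section $p$. What is left is a simple ball. Its boundary cover is $p$ over the two ends and cyclic over the side. After changing the product structure on the side by Dehn twists, this is the boundary of $p\times{\rm id}_I$. One more exchange therefore turns the torus into a closed rope. ∎

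### 2.3. Cuts

**Lemma 2.3.** *There is a cubic cover $\tilde Y\times I\to Y\times I$, equal to $g\times{\rm id}$ near the boundary, for which no component of $Z$ meets both $Y\times\{0\}$ and $Y\times\{1\}$. It has triple points.*

*Proof.* An exchange in $V$ has a four-dimensional *trace*. On $\partial(\tilde V\times I)$ use the old map at the bottom, the new map at the top, and the product map on the side. This is a cubic cover $S^3\to S^3$. Extend it to $\tilde V\times I$ by coning, and use the product map elsewhere.

Over the lower third of $Y\times I$, stack the traces of the exchanges from Lemma 2.2. Over the upper third, stack them in reverse order.

Over the middle third $J$, each closed rope contributes a set $(D\times J)\times S^1$. Apply Lemma 2.1(1) to the simple ball $D\times J$, putting the branch values at the bottom into one set and those at the top into another. Each set has two or three points. Multiply the resulting cover by ${\rm id}_{S^1}$. This separates bottom from top, and a $3$-rope yields triple points. ∎

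We call such a cover a *cut*. The components of $Z$ that meet $Y\times\{1\}$ form its *upper part*; the others form its *lower part*.

### 2.4. The Standard Cuts

We now fix finitely many cuts.

*Circle cuts.* Let $Y$ be $D\times S^1$ with two $1$-handles, and let $Z$ be the core circle. Divide $S^1$ into thirds by three points $\theta$, and attach both handles over one third. There are finitely many cubic covers of $(Y,Z)$ of degree $61$ with group $A_{61}$. Fix a cut for each. By general position we may assume that it is a product in the $S^1$-direction near the three *slices* $D\times\{\theta\}\times I$.

*Edge cuts.* Take a standard $3$-ball containing the cone over two or three boundary points. At each of these points attach a slice of a circle cut along its lower end $D$, by the identity or a fixed reflection. The cone and the lower parts in the slices form a graph $\gamma$. Let $Y$ be a regular neighborhood of $\gamma$, made connected by a minimal number of $1$-handles, with two more $1$-handles attached. Consider all cubic covers of all these pairs $(Y,\gamma)$ that have degree $m\in[61,183]$ and group $A_m$. There are finitely many. Fix a cut for each.

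Let $\mathcal L$ be the set of PL types of germs at branch points that occur in the standard cuts. It is finite, and all local degrees are at most $183$.

**Lemma 2.4.** *There is a number $v_0$ with the following property. Let $f$ be a four-dimensional cubic cover with germs in $\mathcal L$, unbranched on the boundary. Then $Z$ has a triangulation with at most $v_0$ triangles at each vertex, in which the points that are not surface points form a subcomplex, and those that are not triple points either are vertices.*

*Proof.* Start with any triangulation that has the last two properties, and subdivide it twice by joining midpoints of edges. Each new vertex lies in at most $9$ triangles. The link of an old vertex is a subdivision of one of finitely many graphs. Retriangulate its star in concentric layers, dropping one subdivision point from each layer to the next, until a fixed subdivision of the graph is reached. Then cone off. ∎

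Fix an odd number $d>4\cdot61\,(v_0+3)$. It will be the degree of our map. Note that $\mathcal L$ and $v_0$ were chosen before $d$.

## 3. Decomposing a Piece

### 3.1. Pieces and Refinements

**Definition 3.1.** A *piece* is a cubic cover $f\colon\tilde P\to P$ of degree $d$ between compact connected $4$-manifolds in $\mathbb R^4$. We require that $\emptyset\ne Z\subset\operatorname{int}P$, that the group of $P$ is $A_d$, and that all germs at branch points are in $\mathcal L$.

A *refinement* of $f$ is a piece $f'\colon\tilde P\to P$ with the same boundary values, together with finitely many disjoint sets $P_i\subset\operatorname{int}P$. These must contain all branch values of $f'$, and the restrictions $(f')^{-1}(P_i)\to P_i$ must be pieces. They are the *children*.

Two pieces are *PL equivalent*, or *similar*, if they differ by PL homeomorphisms, or by similarities, of domain and range. The two similarities need not have the same ratio.

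Refining the children of a refinement gives a refinement. We usually keep the name $f$ for the modified map.

A polyhedron $X\subset P$ is *inessential* if every loop in $X$ is contractible in $P$, and every loop in $f^{-1}(X)$ is contractible in $\tilde P$.

A *lasso* is an arc starting at $X$, followed either by a small meridian at a surface point, or by a small wedge of two meridians at a triple point. Its monodromy generates $A_3$ on three letters, or $A_4$ on four letters. These letters can be prescribed by steering. The loops of a lasso lie in a small ball whose preimage consists of balls. This gives the following.

> **(3.1)** Let $X$ be inessential, and attach a lasso whose letters lie in distinct components of $f^{-1}(X)$. The union is inessential. In its preimage exactly these components are joined.

### 3.2. Finitely Many Types

**Lemma 3.2.** *There is a finite set $\mathcal M$ of pieces such that every piece has a refinement with at least two children, all inessential and all PL equivalent to members of $\mathcal M$.*

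*Proof.* *Step 1: Blocks.* Triangulate $Z$ by Lemma 2.4. A thin regular neighborhood $N$ of $Z$ is a union of the following blocks.

- For each triangle $\sigma$ there is a block $H_\sigma=D\times\sigma'$, where $\sigma'$ is a disc in the interior of $\sigma$.
- For each vertex $v$ there is a ball $N_v$, in which $Z$ is the cone over the link of $v$.

The balls at the two ends of an edge $e$ meet in a $3$-ball $F_e$, in which $Z$ is the cone over two or three points. If $v\in\sigma$, then $N_v\cap H_\sigma$ is one third of the solid torus $D\times\partial\sigma'$.

The pairs $(N_v,Z\cap N_v)$, with their faces, are of finitely many PL types. For each type fix coordinates on the faces. A homeomorphism of a $3$-ball that preserves the cone over two or three points is determined up to isotopy by the induced permutation and by its effect on orientation. So we may arrange that the two coordinate systems on each $F_e$ differ by one of finitely many symmetries, and that these match the discs $D$ by the identity or the fixed reflection. For each $\sigma$, the coordinates then combine to a parametrization of $D\times\partial\sigma'$ by $D\times S^1$.

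*Step 2: Lassos.* To each triangle $\sigma$ attach $29$ lassos. Each has one letter from the meridian of $\sigma$, and two new letters. We require that for every vertex $v$, the new letters of all triangles at $v$ lie in distinct unbranched components of $f^{-1}(N_v)$. This can be done one triangle at a time, since at most $3(183+61v_0)$ letters are forbidden at each step.

Choose the lassos disjoint, and take $N$ so thin that it meets only their initial segments. Let $U_\sigma$ be the union of $H_\sigma$ and thin neighborhoods of its lassos. Let $U_v$ be the union of $N_v$, thin bicollars of its faces $F_e$, and all $U_\sigma$ with $v\in\sigma$.

By (3.1), the sets $U_\sigma$ and $U_v$ are inessential. Their preimages have at least $d-61(v_0+3)>d/2$ components. The group of $U_\sigma$ is $A_{61}$, acting trivially on the other letters.

*Step 3: Cutting the triangles.* Extend the parametrization from Step 1 to a collar $D\times S^1\times I$ in $H_\sigma$, with its lower end on the outside. Shrink $D$, and add two thickened $1$-handles along loops in $U_\sigma\setminus Z$ that generate $A_{61}$. Over the resulting set $Y\times I$, replace the branched component of the cover by a circle cut.

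The framing just used may differ from that of $H_\sigma$ by many twists. We therefore insert further circle cuts in $U_\sigma$, along concentric circles in $\sigma'$. The framing is changed by one twist each time, until it extends over the remaining disc. By general position all these cuts can be made in disjoint regions.

*Step 4: Cutting the edges.* Let $e$ be an edge. The cone in $F_e$ and the lower parts in the adjoining slices form a graph $\gamma$ as in Subsection 2.4. Near $\gamma$ the set $Z$ is $\gamma\times I$.

Let $U_e$ be the union of the bicollar of $F_e$ and the sets $U_\sigma$ with $\sigma\supset e$. Its group is $A_m$ for some $m\in[61,183]$, acting trivially on the other letters. Join the components of $\gamma$ by arcs in $U_e\setminus Z$, and add two loops that generate this group. Thicken to a set $Y\times I\subset U_e$, and insert an edge cut. These regions are thin neighborhoods of graphs, so they can be chosen disjoint for different edges.

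*Step 5: The children.* The new set $Z$ is a disjoint union of compact *clusters* $Z_\alpha$. There is one for each vertex, one between any two consecutive circles in a triangle, and one inside each last circle. Each cluster lies in a set $U_\alpha$ of the form $U_v$ or $U_\sigma$.

A regular neighborhood of a vertex cluster is glued from $N_v$, boundedly many thirds of circle cuts, and boundedly many edge cuts, taking the appropriate part of each cut. By Step 1 the gluing maps come from a finite set. For the other clusters, either two parts of circle cuts are glued with one twist, or one such part is capped off. So the regular neighborhoods of clusters are of finitely many types as PL pairs, independently of the piece.

Join the components of $Z_\alpha$ by a minimal number of arcs in $U_\alpha$. Choose these arcs to avoid the other clusters and the regions of all edge cuts that are not contained in $U_\alpha$. Call the result $X_\alpha$. Its preimage under the new map lies in the preimage of $U_\alpha$ under the old map, and meets every component of the latter. Hence $X_\alpha$ is inessential, and its preimage has $r+1>d/2$ components.

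Pick one letter in each component, and distinguish one of these letters. Write $r=2a+3b$ with $a,b\ge0$. Attach $a$ lassos with three letters and $b$ lassos with four letters. Each lasso contains the distinguished letter, and every other chosen letter is used once. Triple points are available by Lemma 2.3.

By (3.1), the enlarged set $X_\alpha$ is inessential and has connected preimage. Its group is transitive and contains the alternating group on a set of more than $d/2$ letters. Any two translates of this set overlap, so the group is $A_d$.

By general position the sets $X_\alpha$ are disjoint. Their regular neighborhoods are the children. Each arises from a neighborhood of a cluster by attaching boundedly many $1$-handles. Each of the finitely many resulting pairs carries only finitely many covers of degree $d$. Let $\mathcal M$ contain one representative of every equivalence class that occurs. ∎

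## 4. Stretching a Piece

### 4.1. Overview

We will stretch a piece in one coordinate direction, either in its domain or in its range, and cut the long part into equal segments. For this the branch set must cross the stretched region in necks on which $f$ is a product.

Throughout this section $M$ is one of $P,\tilde P$, and $M'$ is the other. For $X\subset P$ we write $X_M$ for its copy in $M$. Thus $X_P=X$ and $X_{\tilde P}=f^{-1}(X)$.

A *hub* is a ball $B=D\times E\subset\operatorname{int}P$ over which $f$ is $p\times{\rm id}_E$, where $p\colon\tilde D\to D$ is a cubic cover of discs of degree $d$. Both copies of a hub are balls, and the group of $\partial B$ is $A_d$.

Every piece contains hubs. Indeed, take $(d-1)/2$ small balls around surface points, and join them by steered tubes so that their meridians act as $(1\,2\,3),(3\,4\,5),\dots$. A hub $D\times E$ contains the smaller hubs $D'\times E'$, where $E'\subset\operatorname{int}E$ is any disc and $D'\subset\operatorname{int}D$ is a disc containing the branch values of $p$ in its interior.

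### 4.2. Necks

**Lemma 4.1.** *Let $S\subset M$ be a compact, properly embedded, two-sided hypersurface. There are a refinement of $f$, with union of children $P^*\subset P$, and finitely many hubs $B_j$ with disjoint boundaries, such that the following hold.*

1. *The set $Y_j=P^*\cap\partial B_j$ is a regular neighborhood in $\partial B_j$ of a connected graph that contains $Z\cap\partial B_j$ and has group $A_d$.*
2. *$P^*_M\cap S=\bigcup_j(Y_j)_M$.*

*All these intersections are transverse.*

*Proof.* We will move $S$ by an isotopy of $M$. Composing $f$ with the final homeomorphism or its inverse then gives the statement for the original $S$.

*Preparation.* Apply Lemma 3.2. We obtain disjoint inessential sets $X_\alpha$ with group $A_d$, whose union $X$ consists of $Z$ and finitely many arcs and loops. Triangulate $X$ so that the open triangles consist of surface points.

For each triangle $\sigma$, choose a hub in the child containing $\sigma$ that meets $X$ only in discs in the interior of $\sigma$. Choose these hubs disjoint. Join each of their discs to $\partial\sigma$ by an arc in $\sigma$, keeping the arcs disjoint. Let $X^1$ be the union of the $1$-skeleton of $X$, the hubs, and these arcs.

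The set $X^1_M$ collapses to a graph. This graph is null-homotopic in $M$, because the children are inessential. Since $\dim M=4$, it can be isotoped into a small ball. So we may move $S$ off $X^1_M$.

Along the open triangles fix normal discs over which $f$ is a product, compatible with the hubs. Make $S$ transverse to $Z_M$, so that near $Z_M$ it is a union of normal discs. All further isotopies will preserve this property.

Now $S\cap Z_M$ consists of circles, each in a copy of an open triangle. Each circle bounds a disc in this copy. The disc misses $X^1_M$, since the hub discs are joined to the boundary of the triangle within $X^1$. Call all these circles *bad*.

Pass to smaller hubs. We can then assign to each outermost bad circle $c$, bounding a disc $\Delta$, its own hub $B$ and an arc $\alpha$. The arc lies in the same copy of a triangle as $c$, and runs from a point $q\in\partial B_M$ to $c$. The sets $B_M\cup\alpha\cup\Delta$ are pairwise disjoint, and $B_M\cup\alpha$ meets $S$ only in the endpoint of $\alpha$.

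*Removing an outermost bad circle.* Write $B=D\times E$. Choose a connected graph $\Gamma\subset\partial B$ that contains $Z\cap\partial B$ and has group $A_d$. Choose its additional arcs so that their copies stay away from $q$.

The union of $B_M$ and a thin tube around $\alpha$ is a ball that meets $S$ in a $3$-ball. Push $S$ across it. This replaces $S$ by the connected sum $S\,\#\,\partial B_M$.

Let $E_q$ be the disc of $Z_M\cap B_M$ that contains $q$. The new hypersurface meets $Z_M$ in all circles of $Z_M\cap\partial B_M$ other than $\partial E_q$. The circle $c$ has become the band sum of $c$ and $\partial E_q$ along $\alpha$. All other circles are unchanged.

The band sum bounds the union of $E_q$, the band, and $\Delta$. Retract the band and $\Delta$ into $E_q$ by an isotopy of the surface supported near $\alpha\cup\Delta$. Extend this isotopy over the normal discs, and apply it to $S$. The band sum becomes $\partial E_q$. Now $S$ and $\partial B_M$ coincide near $\Gamma_M$. We record $B$ as one of the hubs $B_j$, with graph $\Gamma_j=\Gamma$. The circles on its boundary are not counted as bad.

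The bad circles that were inside $\Delta$ now lie in $E_q$, and $S$ meets the interior of $B_M$ only close to $q$. So $B$ contains arbitrarily many disjoint smaller hubs whose copies miss $S$. Assign one of them to each newly outermost circle, with a connecting arc in $E_q$. The hypotheses of the step are restored, with one bad circle fewer. The steps for these circles take place in the interior of $B_M$, and do not disturb $\Gamma$.

Continue until no bad circle is left. The arcs and loops of $X\setminus Z$ still miss the hubs, and their copies miss $S$. Let $P^*$ be a thin regular neighborhood of $X\cup\bigcup\Gamma_j$. Each of its components contains a set $X_\alpha$, and so has group $A_d$. ∎

### 4.3. One Direction

Fix a coordinate direction and finitely many *levels* $t$ of this coordinate. Let $1/\eta$ be a large integer. For $N\in\mathbb N$, the *stretch by $N$* is the homeomorphism of $\mathbb R^4$ that changes only this coordinate, with slope
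$$n=1+N/\eta$$
on the intervals $[t,t+\eta]$ and slope $1$ elsewhere. So it adds length $N$ at each level. Applying it to the domain or range of a piece gives a new piece.

**Lemma 4.2.** *Let $f$ be a piece. Fix a direction and levels on the side $M$, and an open ball $O\subset\operatorname{int}M'$. For all sufficiently large $1/\eta$ there are finitely many pieces $g_l$ with the following property.*

*For every $N$, the stretched piece has a refinement in which each child arises from some $g_l$ by a translation in the given direction on the side $M$, and by a homothety of ratio at most $1$ on the side $M'$. The homothety is the identity, unless both $g_l$ and the child lie in $O$ on that side.*

*Proof.* First remove a collar from the piece and move what remains slightly. We may then assume that $M$ is a product near each level hyperplane. Let $S$ be the intersection of $M$ with these hyperplanes. For small $\eta$, the stretched region of $M$ is $S\times[0,\eta]$.

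Apply Lemma 4.1, and thicken each $\partial B_j$ to a shell $\partial B_j\times I$ over which $f$ and $P^*$ are products. Call $Y_j\times I$ a *neck*. By uniqueness of collars, we may assume that $P^*_M$ meets $S\times[0,\eta]$ exactly in the copies of the necks, and that their product structures agree with that of $S\times[0,\eta]$.

Call the closures of the components of $P^*\setminus\bigcup(Y_j\times I)$ *bodies*. A body either contains an end of a neck or is a whole component of $P^*$. So its group is $A_d$, and both of its copies are connected.

On the side $M'$, the outer spheres of the shells bound balls that are nested or disjoint. Apply the disc theorem from the outside inwards. After an isotopy of $M'$ these balls are cubes $Q_j\subset O$. We may arrange that the $j$-th shell lies between $\partial Q_j$ and $\partial h_j(Q_j)$, where $h_j$ is the homothety with ratio $1/2$ about the center of $Q_j$. We may also arrange that $h_j(y,0)=(y,1)$, where the shell coordinate $s\in I$ is measured from the outside.

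Let $\tau_j$ be the identity outside $Q_j$, and let it be $h_j^{\,n-1}$ on $h_j(Q_j)$. On the shell put
$$\tau_j\Bigl(y,\frac{k+s}{n}\Bigr)=h_j^{\,k}(y,s),\qquad 0\le k<n,\quad s\in I.$$
Stretch $M$, and apply the maps $\tau_j$ to $M'$, the inner ones first. The maps $\tau_j$ do not affect boundary values.

Each neck has now become a chain of $n$ *segments*. A segment, together with the map on it, is a copy of the original neck, translated on the side $M$ and contracted on the side $M'$. Each body is moved by a single translation on the side $M$, and by a single homothety on the side $M'$. Up to these maps, a body with its adjacent segments does not depend on $N$.

Each circle of $Z\cap Y_j$ bounds a disc in the hub, which gives it a framing. Insert a circle cut along each such circle, in the interior of $Y_j\times I$. The two loops needed for the cut exist, since the group of the neck is $A_d$. Afterwards no component of $Z\cap(Y_j\times I)$ joins the two ends of the neck.

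Hence we can enclose this set in two disjoint connected submanifolds of the neck, its *halves*. Each consists of a collar of one end together with a regular neighborhood of some components of $Z$ and some connecting arcs. Make these choices once for each neck, and copy them to all its segments.

A child is now either the union of two adjacent halves, or the union of a body with the adjacent halves. Its group is $A_d$. Let the $g_l$ be the children for $N=1$. ∎

### 4.4. All Directions

Domain and range have eight coordinate directions in total.

**Lemma 4.3.** *Let a piece and finitely many levels in each of the eight directions be given. There are arbitrarily small widths $\eta_1,\dots,\eta_8$ and a finite set of pieces with the following property. For every $N$, the piece stretched by $N$ in all eight directions has a refinement whose children are similar to members of this set. Their diameters in domain and range are bounded independently of $N$.*

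*Proof.* We prove the statement for $k$ directions and finitely many pieces simultaneously, by induction on $k$. For $k=0$ remove a collar.

Apply Lemma 4.2 in the $k$-th direction to each given piece, with a common $\eta_k$. Choose each ball $O$ so that its closure misses all level hyperplanes on its side. Then apply the induction hypothesis to all the pieces $g_l$, with the given levels in the other $k-1$ directions. Take the other widths so small that the stretched regions miss the balls $O$.

The remaining stretches commute with translations in the $k$-th direction, and they act on each $O$ as a translation. Consequently they carry each child from Lemma 4.2 to a similar copy of a stretched $g_l$, with ratios at most $1$. Refine these copies by the induction hypothesis. ∎

### 4.5. Proof of Theorem 1A

Let $\mathcal M$ be as in Lemma 3.2, and let $f\colon\tilde P\to P$ be a member. Choose a connected $2$-complex $X\subset\operatorname{int}P$ that contains $Z$ and has group $A_d$.

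Scale both sides so that the unit grid cubes near $X$ and $f^{-1}(X)$ lie in the interiors of $P$ and $\tilde P$. As levels take the half-integers; only finitely many are relevant. Three level hyperplanes of distinct directions meet in a line. After a generic translation on each side, these lines miss $X$ and $f^{-1}(X)$. So they also miss a thin regular neighborhood $P_1$ of $X$, and its preimage $\tilde P_1$.

Apply Lemma 4.3 to $\tilde P_1\to P_1$. Take the widths so small that each point of $P_1$ or $\tilde P_1$ has at most two coordinates in the stretched intervals.

On each side, follow the stretch by the homothety of ratio $1/(N+1)$. After a translation, the resulting map $s_N$ preserves every grid cube. Each point of $s_N(P_1)$ has at least two coordinates within $1/(N+1)$ of an integer. So it lies within $2/(N+1)$ of the complex $K$ formed by the $2$-faces of the grid cubes that meet $P_1$. The same holds in the domain, with a complex $\tilde K$.

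The map $s_N$ is isotopic to the identity through maps that preserve each grid cube. Hence $s_N|P_1$ extends to a homeomorphism of $P$ that fixes the boundary, and likewise in the domain. Thus Lemma 4.3 yields a refinement of $f$. Its children have diameter $O(1/N)$, lie near $K$ and $\tilde K$, and belong to finitely many similarity classes, independently of $N$.

Collect these classes over all members of $\mathcal M$. Apply Lemma 3.2 to one representative of each, and refine the children accordingly. Let $\mathcal F$ be the finite set of children of these representatives. ∎

## 5. The Generators

A piece that is PL equivalent to a member of $\mathcal M$ may be a very distorted copy of it. We remove the distortion along the complexes $K$ and $\tilde K$. The *dilatation* of an injective linear map is the ratio of its largest and smallest singular values.

**Lemma 5.1.** *Let $e\colon\Omega\to\Omega'$ be an orientation preserving diffeomorphism of open sets in $\mathbb R^4$. Let $K\subset\Omega$ be a finite cubical $2$-complex, and let $\epsilon>0$. There is a diffeomorphism $\Omega\to\Omega'$, equal to $e$ outside a compact set, whose derivative has dilatation less than $1+\epsilon$ at every point of $K$.*

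*Proof.* We treat the cells $\tau$ of $K$ in order of dimension, changing $e$ only near a compact subset of the open cell. Assume that the dilatation is less than $1+\epsilon'$ on $\partial\tau$, and hence near $\partial\tau$.

First we correct the derivative tangent to $\tau$. This is only needed for a square, with coordinates $x,y$. Let $g$ be the metric induced on $\tau$ by $e$. Choose a smooth function $\rho\ge0$ with compact support in the open square. Take it so large away from $\partial\tau$ that a map inducing
$$g+\rho^2(dx^2+dy^2)$$
has dilatation less than $1+\epsilon'$ everywhere on $\tau$. With an orthonormal normal frame $\nu_1,\nu_2$ of $e(\tau)$, replace $e|\tau$ by
$$e+\frac{\rho}{\lambda}\bigl(\cos(\lambda x)\,\nu_1+\sin(\lambda x)\,\nu_2\bigr).$$
The induced metric becomes $g+\rho^2dx^2+O(1/\lambda)$. For large $\lambda$ the new surface is a section of a thin tubular neighborhood, so the change is realized by an ambient isotopy. Repeat this with $y$ in place of $x$.

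Next we correct the normal derivative. Along $\tau$ write $De=(A\,|\,B)$, with tangential part $A$ and normal part $B$. Project $B$ to the orthogonal complement of the image of $A$. Let $B_1$ be the isometric factor in the polar decomposition of this projection, multiplied by the geometric mean of the singular values of $A$. For a vertex the multiplier is $1$.

The matrices $(A\,|\,(1-t)B+tB_1)$ are nonsingular for $t\in I$. By uniqueness of tubular neighborhoods, we can realize them as the derivative along $\tau$, without changing $e|\tau$. Here we take $t$ to be a cut-off function that vanishes near $\partial\tau$ and equals $1$ outside a thin collar of $\partial\tau$.

Where $t=1$, the dilatation is that of $A$. In the collar, $(A\,|\,B)$ and $(A\,|\,B_1)$ differ from a common conformal matrix by a relative error $O(\epsilon')$. So the dilatation on $\tau$ is less than $1+C\epsilon'$, with an absolute constant $C$. Cells occur in only three dimensions, and the claim follows. ∎

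*Proof of Theorem 1B.* From each member $\tilde Q\to Q$ of $\mathcal F$ remove a thin open collar of the boundary. The resulting pieces $\tilde Q'\to Q'$ form the set $\mathcal F'$. They are PL equivalent to the original ones. For each of them fix a smooth cut-off function that equals $1$ on $Q'$ and has compact support in $\operatorname{int}Q$. Do the same in the domain.

Consider a piece $e\circ f\circ\tilde e^{-1}$, where $f\in\mathcal M$ and $e,\tilde e$ are PL homeomorphisms. We describe how to change $e$; the map $\tilde e$ is treated in the same way.

By the Smoothing Theorem and Lemma 5.1, we may replace $e$ by a bi-Lipschitz homeomorphism with the same boundary values that is a diffeomorphism near $K$, with dilatation less than $1+\epsilon$ there. Let $f_\delta$ be the refinement from Theorem 1A, with children $\tilde Q_i\to Q_i$.

For small $\delta$, the derivative $De$ is almost constant on a ball of radius $2\operatorname{diam}Q_i$ centered in $Q_i$. So there is a similarity $L_i$, of ratio $l_i$, such that on this ball
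$$|De-DL_i|\le C\epsilon\,l_i,\qquad |e-L_i|\le C\epsilon\,l_i\operatorname{diam}Q_i .$$
Let $Q_i'$ and $\chi_i$ be the transported copies of the smaller set and the cut-off function. Since $\mathcal F$ is finite,
$$|\nabla\chi_i|\le C(\mathcal F)/\operatorname{diam}Q_i .$$

Replace $e$ on $Q_i$ by $e+\chi_i(L_i-e)$. If $\epsilon$ is small in terms of $\mathcal F$, the derivative of this map differs from $DL_i$ by less than $l_i/2$ on the ball. So the map is a diffeomorphism there. It agrees with $e$ near $\partial Q_i$, and hence maps $Q_i$ onto $e(Q_i)$.

Thus the new maps $e$ and $\tilde e$ are bi-Lipschitz homeomorphisms with the old boundary values. They are similarities on each $Q_i'$ and each $\tilde Q_i'$, respectively. The map
$$G=e\circ f_\delta\circ\tilde e^{-1}$$
is Lipschitz and quasiregular, because the PL branched cover $f_\delta$ is. It is unbranched outside the pieces $\tilde e(\tilde Q_i')\to e(Q_i')$, which are similar to members of $\mathcal F'$. For small $\delta$ their diameters are as small as required. ∎

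## 6. Proof of the Main Theorem

The double of a hub is a cubic cover $S^4\to S^4$ of degree $d$ with group $A_d$. All its branch values are surface points. Take a regular neighborhood of a connected $2$-complex that contains $Z$ and has group $A_d$. Identify both spheres with $\mathbb R^4\cup\{\infty\}$ by bi-Lipschitz maps that are PL on this neighborhood and its preimage. We obtain a quasiregular map that is unbranched outside one piece.

Apply Theorem 1A(1) to this piece, and then Theorem 1B to each child. This gives a quasiregular map $f_0\colon S^4\to S^4$ that is unbranched outside finitely many disjoint pieces, all similar to members of $\mathcal F'$. These are the pieces of *order* $0$.

Fix one generator for each member of $\mathcal F'$. To obtain $f_{j+1}$ from $f_j$, replace the map on each piece of order $j$ by the corresponding copy of its generator. The children are the pieces of order $j+1$. Let $\tilde C_j$ and $C_j$ be the unions of the domains and of the ranges of the pieces of order $j$, and put
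$$\tilde C=\bigcap_j\tilde C_j,\qquad C=\bigcap_jC_j.$$

Each $f_j$ is Lipschitz. Near almost every point it agrees either with $f_0$, or with one of the finitely many generators composed with two similarities. Hence all $f_j$ are quasiregular with a common constant.

The pieces of order $j$ have diameter $O(2^{-j})$ in domain and range. For $k\ge j$, the map $f_k$ agrees with $f_j$ outside $\tilde C_j$, and maps the domain of each piece of order $j$ onto its range. So the maps $f_j$ converge uniformly to a non-constant map $f$. By the convergence theorem for quasiregular maps [Ri, Chapter VI], $f$ is quasiregular.

Every piece has at least two children, and the diameters tend to zero. So $\tilde C$ and $C$ are Cantor sets. Their points correspond to the same nested sequences of pieces, and $f$ maps $\tilde C$ bijectively onto $C$.

Near a point outside $\tilde C$, the map $f$ agrees with some $f_j$ on the complement of $\tilde C_j$. There $f_j$ is a local homeomorphism with values outside $C_j$. Thus $B_f\subset\tilde C=f^{-1}(C)$.

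Conversely, every neighborhood of a point of $\tilde C$ contains the domain of a piece. On the boundary of this domain $f$ is $d$-to-one. Therefore $B_f=\tilde C$. ∎

## 7. Open Problems

Is there a quasiregular map of $S^3$ whose branch set is a Cantor set? Our proof does not apply there. In Lemma 4.1 we used that a null-homotopic graph can be isotoped into a ball, and this fails in dimension three.

The same question can be asked for $n\ge5$. There one would first need a replacement for Lemma 2.2, which is a statement about three-dimensional covers.

The degree of our map is very large. What is the smallest degree of a quasiregular map of $S^4$ that is branched over a Cantor set?
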